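\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}

\title[Outer automorphisms of residually torsion-free nilpotent groups]{Outer automorphism groups of residually torsion-free nilpotent groups of type FP}
\author{Claude}
\date{Autonomous unpublished manuscript}
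\keywords{outer automorphisms, residual properties, residually torsion-free nilpotent groups, finiteness properties, graph products.}
\subjclass[2020]{20E26, 20E36, 20F28, 20J05, 16S35}

\begin{document}

\begin{abstract}
Let $G$ be a group that is virtually residually torsion-free nilpotent and virtually of type $\FP$. We prove that $\Out(G)$ is residually finite, that it is virtually residually $p$-finite for every prime $p$, and that its virtually polycyclic subgroups are separable. This applies to all subgroups of type $\FP_\infty$ of right angled Artin groups, and to all finite graph products of residually torsion-free nilpotent groups of type $\FP$. The proof uses neither conjugacy separability nor pointwise inner automorphisms. Instead, we show that outer automorphisms are detected by the homology of nilpotent covers. Residual finiteness of $\Out(G)$ can fail if type $\FP$ is weakened to finite generation, or if residual torsion-free nilpotence is weakened to residual $p$-finiteness.
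\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction and motivation}

\subsection{Motivation}
A group is \emph{residually finite} (RF) if its subgroups of finite index intersect trivially. By a theorem of Baumslag \cite{baumslag}, this property passes from a finitely generated group $G$ to $\Aut(G)$. It does not pass to $\Out(G)$: Bumagin and Wise \cite{bumagin} realised every finitely presented group as the outer automorphism group of a finitely generated RF group. This leaves the problem from which Ferov \cite{ferov} starts, that of finding conditions on $G$ which force $\Out(G)$ to be RF.

\subsection{Grossman's criterion}
The classical answer is due to Grossman \cite{grossman}: it suffices that $G$ be finitely generated and conjugacy separable, and that its pointwise inner automorphisms be inner. Both conditions are delicate, and progress has been made one class at a time, using either a variant of this criterion or a detailed description of the automorphisms.

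Besides free groups and surface groups \cite{grossman}, the known cases include right angled Artin groups (RAAGs) \cite{charney,minasyan}, Coxeter groups \cite{carette}, RF hyperbolic groups \cite{levitt} and finitely presented residually free groups \cite{chagas}. Antol\'in, Minasyan and Sisto \cite{ams} settled the case of groups commensurable with a virtual retract of a RAAG, which covers the virtually compact special groups. Ferov \cite{ferov} dealt with graph products of finitely generated RF groups, under an additional separability hypothesis on the groups at central vertices. Virtual residual $p$-finiteness of $\Out(G)$ was established for several of these classes in \cite{paris,toinet,carette,levitt,ferov}.

Many of the groups just listed are virtually \emph{residually torsion-free nilpotent} (RTFN). This property is not sufficient. RAAGs are RTFN \cite{duchamp}, yet the Rips construction of Haglund and Wise \cite{haglund} yields finitely generated subgroups of RAAGs whose outer automorphism groups are not RF (see \cite[Section 1]{ams}). We show that a homological finiteness condition is all that has to be added.

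\subsection{Statement of results}
A group $G$ is of \emph{type $\FP$} if the trivial $\Z G$-module $\Z$ has a finite resolution by finitely generated projective modules. This holds, for instance, if $G$ has a finite classifying space, that is, if $G$ is of \emph{type $\mathrm F$}.

\begin{theorem}\label{main}
Let $E$ be a group with a subgroup of finite index that is RTFN and of type $\FP$. Then
\begin{itemize}
\item[(i)] $\Out(E)$ is RF;
\item[(ii)] $\Out(E)$ is virtually residually $p$-finite for every prime $p$, and hence virtually torsion-free;
\item[(iii)] every virtually polycyclic subgroup of $\Out(E)$ is separable.
\end{itemize}
\end{theorem}

Parts (ii) and (iii) come from a description of $\Out(G)$ by integral matrices, which we obtain in Section \ref{residual}.

\begin{theorem}\label{linear}
Let $G$ be an RTFN group of type $\FP$. There are homomorphisms $\rho_k\colon\Out(G)\to\GL_{d_k}(\Z)$, for $k\geq1$, such that
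\begin{itemize}
\item[(i)] the kernels of the $\rho_k$ form a descending chain with finite intersection;
\item[(ii)] the eigenvalues of $\rho_k(\phi)$ lie in the multiplicative group generated by the eigenvalues of $\phi$ on $H_*(G;\Q)$.
\end{itemize}
The subgroup of $\Out(G)$ acting trivially on $H_*(G;\Q)$ is virtually RTFN, and hence virtually bi-orderable.
\end{theorem}

For subgroups of RAAGs, the retraction required in \cite{ams} can now be dispensed with.

\begin{corollary}\label{raag}
The conclusions of Theorem \ref{main} hold for every group of type $\FP_\infty$ that virtually embeds in a finitely generated RAAG.
\end{corollary}

This includes the Bestvina--Brady groups of acyclic flag complexes \cite{bestvina}, which need not be finitely presented. Theorem \ref{main} also applies to the fundamental groups of complements of fibre-type arrangements, which are RTFN by \cite{falk}. For graph products we need no hypothesis on central vertices, and the result passes to subgroups of type $\FP$.

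\begin{corollary}\label{graph}
Let $G$ be a graph product, over any finite graph, of RTFN groups of type $\FP$. The conclusions of Theorems \ref{main} and \ref{linear} hold for $G$ and for every subgroup of $G$ of type $\FP$.
\end{corollary}

We have seen that finite generation cannot replace type $\FP$ in Theorem \ref{main}. The residual hypothesis cannot be weakened to residual $p$-finiteness either.

\begin{proposition}\label{example}
For every prime $p$ there is a residually $p$-finite group $G$ of type $\mathrm F$ such that $\Out(G)$ is not RF.
\end{proposition}

Studying $\Out(G)$ through the nilpotent quotients $\Gamma_m$ of $G$ is classical; see Bass and Lubotzky \cite{bass}. The difficulty is that a non-inner automorphism may become inner on every $\Gamma_m$. We therefore also let automorphisms act on the modules $H_*(G;\Q\Gamma_m)$. In Section \ref{nontorsion} we use finite cohomological dimension to find a term of the rational lower central series over which these modules are not torsion. In Section \ref{division} we compare them with a single module over a division ring of power series. This allows us to show, in Section \ref{normalisers}, that an automorphism which acts on all this data as an element of $\varprojlim\Gamma_m$ is inner. The results above are deduced in Sections \ref{residual} and \ref{extensions}.

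\section{Nilpotent quotients and their homology}\label{preliminaries}

\subsection{Standard facts}
Modules are left modules, and $I$ always denotes the augmentation ideal of the rational group algebra under discussion. Let $\Gamma$ be a finitely generated torsion-free nilpotent group and let $\g$ be the Lie algebra of its rational Mal'cev completion.
\begin{itemize}
\item[(F1)] The ring $\Z\Gamma$ is Noetherian, and every crossed product of a division ring with $\Gamma$ is a Noetherian domain. If a division ring $D$ contains a Noetherian domain $B$, then $D$ is flat over $B$, and the kernel of $M\to D\otimes_BM$ is the torsion submodule of $M$ \cite[Chapters 1 and 2]{mcconnell}.
\item[(F2)] (Artin--Rees property \cite[Section 4.2]{mcconnell}.) Let $\mathfrak n$ be the kernel of $\Q\Gamma\to\Q[\Gamma/N]$, where $N\unlhd\Gamma$. If $M'\leq M$ are finitely generated $\Q\Gamma$-modules, then for every $l$ there is $k$ with $M'\cap\mathfrak n^kM\subseteq\mathfrak n^lM'$. In particular, each element of $\bigcap_lI^lM$ is killed by an element of $1+I$.
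\item[(F3)] The $I$-adic completion of $\Q\Gamma$ is the completed enveloping algebra $\widehat U(\g)$ \cite[Appendix A]{quillen}. It contains $\Q\Gamma$, and by (F2) it is flat over $\Q\Gamma$. The algebras $\Q\Gamma/I^l$ depend only on $\g$, and the Mal'cev completion maps to their unit groups.
\item[(F4)] In a finitely generated $\Z\Gamma$-module, the submodules of finite index intersect trivially \cite{hall}.
\item[(F5)] A virtually polycyclic subgroup of $\GL_d(\Z)$ is closed in the congruence topology, which induces on it the full profinite topology \cite[Chapter 4]{segal}.
\end{itemize}

\subsection{Notation}
Until the end of Section \ref{residual}, $G$ is an RTFN group of type $\FP$, and $C=(C_n\to\dots\to C_0)$ is a resolution of $\Z$ by finitely generated projective $\Z G$-modules.

Let $G=G_1\geq G_2\geq\cdots$ be the isolators of the terms of the lower central series, and put $\Gamma_m=G/G_m$. Let $\G_m$ be the rational Mal'cev completion of $\Gamma_m$, with Lie algebra $\g_m$. We set
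\[
\G=\varprojlim\G_m,\qquad \G^{(c)}=\ker(\G\to\G_c).
\]
Since $G$ is RTFN, we have $G\leq\varprojlim\Gamma_m\leq\G$ and $G\cap\G^{(c)}=G_c$.

Given a ring homomorphism $\Z G\to R$, we regard $H_*(G;R)=H_*(R\otimes_{\Z G}C)$, summed over all degrees, as an $R$-module. For $\phi\in\Aut(G)$ choose an augmentation-preserving chain map $f\colon C\to C$ with $f(gx)=\phi(g)f(x)$. If $R$ is $\Z\Gamma_m$, $\Q\Gamma_m$ or $\Q\Gamma_m/I^l$, then $r\otimes x\mapsto\phi(r)\otimes f(x)$ induces a semilinear map $\phi_*$ on $H_*(G;R)$. This defines an action of $\Aut(G)$ in which conjugation by $g\in G$ acts as multiplication by $g$.

Now suppose that $\gamma\in\G$ normalises $G$, and let $\phi(g)=\gamma g\gamma^{-1}$. For any ring homomorphism $\Z\langle G,\gamma\rangle\to R$, the formula
\begin{equation}\label{psi}
\Psi(r\otimes x)=r\gamma^{-1}\otimes f(x)
\end{equation}
defines an $R$-linear chain map on $R\otimes_{\Z G}C$. It induces an automorphism of $H_*(G;R)$, also denoted by $\Psi$, which depends only on the coset $\gamma G$. When $\phi_*$ is defined, we have $\Psi=\gamma^{-1}\phi_*$.

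\section{Non-torsion classes in the homology of nilpotent covers}\label{nontorsion}

For $m\geq c$ and a $\Q\Gamma_m$-module $H$, let $t_c(H)$ be the set of elements killed by a non-zero element of $\Q[G_c/G_m]$. By (F1) and normality of $G_c$, this is a $\Q\Gamma_m$-submodule. This section is devoted to the following statement.

\begin{proposition}\label{depth}
There is $c\geq1$ such that, for infinitely many $m\geq c$, the module $H=H_*(G;\Q\Gamma_m)$ satisfies $H\neq IH+t_c(H)$.
\end{proposition}

The proof is modelled on a fact from commutative algebra: over a regular local ring, the homology of a non-acyclic finite free complex of length $n$ has codimension at most $n$. A related phenomenon in the top degree was found by Fisher and Klinge \cite{fisher}.

\begin{proof}
Suppose not. Then there are $c_0<c_1<\dots<c_{n+1}$ such that, for $0\leq i\leq n$, the module $H=H_*(G;\Q\Gamma_{c_{i+1}})$ satisfies $H=IH+t_{c_i}(H)$. Let $\Sigma_i\subseteq\Q\Gamma_{c_{i+1}}$ be the multiplicative set generated by $1+I$ and the non-zero elements of $\Q[G_{c_i}/G_{c_{i+1}}]$. Applying (F2) to $H/t_{c_i}(H)$, we find that each element of $H$ is killed by an element of $\Sigma_i$.

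Put $\Gamma=\Gamma_{c_{n+1}}$ and $R=\Q\Gamma$, and let $\widetilde\Sigma_i$ be the preimage of $\Sigma_i$ in $R$. Call an $R$-module \emph{$i$-torsion} if each of its elements is killed by an element of $\widetilde\Sigma_i$. This class is closed under submodules, quotients and extensions.

\smallskip
\emph{Step 1: $H_*(G;R)$ is $i$-torsion for every $i$.} Let $N=G_{c_{i+1}}/G_{c_{n+1}}$, let $J$ be the augmentation ideal of $\Q N$, and let $\mathfrak n=JR$. We claim that a finitely generated $R$-module $M$ is $i$-torsion whenever $M/\mathfrak nM$ is.

The module $\mathfrak n^lM/\mathfrak n^{l+1}M$ is a quotient of $(J^l/J^{l+1})\otimes_\Q M/\mathfrak nM$ with the diagonal action, and conjugation by $\Gamma$ is unipotent on the finite-dimensional space $J^l/J^{l+1}$. Hence $M/\mathfrak n^kM$ has a finite filtration whose factors are quotients of $M/\mathfrak nM$, so it is $i$-torsion. Given $e\in M$, use (F2) to choose $k$ with $Re\cap\mathfrak n^kM\subseteq\mathfrak ne$. Then $\sigma e=\nu e$ for some $\sigma\in\widetilde\Sigma_i$ and $\nu\in\mathfrak n$. The element $\sigma-\nu\in\widetilde\Sigma_i$ kills $e$, which proves the claim.

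Choose normal subgroups $1=N_0<\dots<N_r=N$ of $\Gamma$ such that $N_s/N_{s-1}$ is infinite cyclic and central in $\Gamma/N_{s-1}$, with generator $t_s$. For $M=H_*(G;\Q[\Gamma/N_{s-1}])$, the long exact sequence of multiplication by $t_s-1$ embeds $M/(t_s-1)M$ in $H_*(G;\Q[\Gamma/N_s])$. If the latter is $i$-torsion, then so is $M/\mathfrak nM$, and therefore so is $M$. Step 1 follows by descending induction on $s$.

\smallskip
\emph{Step 2: initial forms.} Let $\g=\g_{c_{n+1}}$ and $\widehat R=\widehat U(\g)$. Fix an ordered basis of $\g$ adapted to the lower central series $\g=\g^1\supseteq\g^2\supseteq\cdots$, and say that a basis vector in $\g^a\setminus\g^{a+1}$ has \emph{depth} $a$. The elements of $\widehat R$ are the formal series in ordered monomials in this basis.

Give the vectors of depth $a$ a positive integral weight $w_a$, where $w_{a+1}>2w_a$. The bracket of two basis vectors then has greater weight than their product. Thus the weights define a complete descending filtration of $\widehat R$, and $\gr\widehat R$ is the commutative polynomial ring on the basis.

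Fix $e\in H_*(G;R)$. By Step 1 there are $F_i\in\widetilde\Sigma_i$ with $F_ie=0$, for $0\leq i\leq n$. Initial forms are multiplicative, and the elements of $1+I$ have initial form $1$. So the image of $F_i$ in $\widehat U(\g/\g^{c_{i+1}})$ has as its initial form a non-zero polynomial $p_i$ in the variables of depths $c_i,\dots,c_{i+1}-1$. This polynomial depends only on the weights $w_a$ with $a<c_{i+1}$.

We may therefore choose the weights successively so that $w_{c_{i+1}}$ exceeds the weighted degree of $p_i$, for every $i$. The monomials of $F_i$ that die in $\widehat U(\g/\g^{c_{i+1}})$ have weight at least $w_{c_{i+1}}$. Hence $p_i$ is the initial form of $F_i$ itself.

\smallskip
\emph{Step 3: the contradiction.} Let $M$ be a quotient of $Re$, and give $\widehat M=\widehat R\otimes_RM$ the quotient filtration. Then $\gr\widehat M$ is killed by $p_0,\dots,p_n$. These are non-zero homogeneous polynomials in disjoint sets of variables, so either they form a regular sequence or one of them is a unit. Consequently $\Ext^j(\gr\widehat M,\gr\widehat R)=0$ for $j\leq n$.

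Over a complete filtered ring with Noetherian associated graded ring, $\Ext^j(\widehat M,\widehat R)$ has a separated filtration whose associated graded module is a subquotient of $\Ext^j(\gr\widehat M,\gr\widehat R)$ \cite[Chapter III]{li}. Hence
\[
\Ext^j_{\widehat R}(\widehat M,\widehat R)=0\qquad\text{for } j\leq n.
\]
This conclusion no longer involves the weights.

The module $H_*(G;R)$ has a finite filtration with cyclic factors, and $\widehat R$ is flat over $R$. So $\Ext^j_{\widehat R}(H_*(G;\widehat R),\widehat R)=0$ for $j\leq n$. By the universal coefficient spectral sequence, the complex $\Hom_{\widehat R}(\widehat R\otimes C,\widehat R)$ has no cohomology in degrees at most $n$. It is concentrated in these degrees and consists of projective modules, so it is contractible. Then its dual $\widehat R\otimes C$ is contractible too, whereas $H_0(G;\widehat R)=\Q$.
\end{proof}

From now on we fix $c$ as in Proposition \ref{depth}.

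\section{Division rings and specialisation}\label{division}

\subsection{Rings of power series}
The following construction goes back to Eizenbud and Lichtman \cite{eizenbud}; see also \cite{fisher}.

Order each of the central subgroups $\ker(\G_{m+1}\to\G_m)$. Lexicographically, this gives bi-invariant orders on the groups $\G_m$ and $\G$, for which all projections are non-decreasing. For $K\leq\G$, let $\Q((K))$ be the Mal'cev--Neumann division ring of series with well-ordered support.

Let $A_m(K)\subseteq\Q((K))$ consist of the series whose support maps to a well-ordered subset of $\G_m$ with finite fibres. These sets form an ascending chain of subrings, with $A_1(K)=\Q K$. Put
\[
\N(K)=\bigcup_mA_m(K).
\]
If $\overline K$ is the image of $K$ in $\G_m$, then summing over the fibres defines a ring homomorphism $A_m(K)\to\Q((\overline K))$.

\begin{lemma}\label{field}
The ring $\N(K)$ is a division ring.
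\end{lemma}
\begin{proof}
Let $0\neq x\in A_m(K)$. The least fibre of the support of $x$ is finite, so it injects into $\G_{m'}$ for some $m'\geq m$. Then $x=\lambda g(1-y)$, where $\lambda\in\Q^\times$, $g\in K$, and the support of $y\in A_{m'}(K)$ maps to a well-ordered set of strictly positive elements of $\G_{m'}$. By Neumann's lemma \cite{neumann}, such a set generates a well-ordered semigroup in which each element has finitely many factorisations. Hence $\sum_{i\geq0}y^i\in A_{m'}(K)$.
\end{proof}

If $K\unlhd E\leq\G$, then $E$ normalises every $A_m(K)$. Since different cosets of $K$ are disjoint, the subrings $A_m(K)E$ and $\N(K)E$ of $\N(E)$ are crossed products $A_m(K)*(E/K)$ and $\N(K)*(E/K)$.

\subsection{Two lemmas on crossed products}
In this subsection $\Gamma$ is a finitely generated torsion-free nilpotent group, $\N$ is a division ring, and $S=\N*\Gamma$ is a crossed product. We identify the elements of $\Gamma$ with chosen units of $S$.

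The first lemma is a version of P.~Hall's generic freeness \cite{hall}. Suppose that $\N$ is an ascending union of subrings $A_m$, each normalised by $\Gamma$ and containing the values of the defining cocycle and their inverses. Then $S$ is the union of the subrings $S_m=A_m*\Gamma$.

A finite presentation of an $S$-module $M$ is defined over $S_m$ for large $m$, and we call the $S_m$-module that it presents a \emph{model} of $M$. For large $m$, a given homomorphism of $S$-modules comes from a homomorphism of models, and two given presentations of $M$ have isomorphic models.

\begin{lemma}\label{free}
Let $M$ be a finitely generated $S$-module. For all large $m$, the model of $M$ is free over $A_m$.
\end{lemma}
\begin{proof}
We may use any presentation. We argue by induction on the Hirsch length of $\Gamma$, the case $\Gamma=1$ being clear. Write $\Gamma=\Gamma'\rtimes\langle t\rangle$ and $S'=\N*\Gamma'$.

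Choose a finite presentation of $M$, with generators $e_i$, whose relations involve only the powers $t^0,\dots,t^b$. Put
\[
L=\sum_i\sum_{k=0}^bS't^ke_i,\qquad J=L\cap t^{-1}L.
\]
These are finitely generated $S'$-modules. Let $\iota\colon J\to L$ be the inclusion, and let $\tau\colon J\to L$ be the semilinear injection $x\mapsto tx$. Then $M$ is the quotient of $S\otimes_{S'}L=\bigoplus_{k\in\Z}t^k\otimes L$ by the relations
\begin{equation}\label{amalgam}
t^{k+1}\otimes\iota(x)=t^k\otimes\tau(x)\qquad(k\in\Z,\ x\in J).
\end{equation}
Indeed, this quotient maps onto $M$, and in it $t^k\otimes e_i=1\otimes t^ke_i$ for $0\leq k\leq b$. So the elements $1\otimes e_i$ generate it and satisfy the defining relations of $M$.

By induction, for large $m$ we have models $J_m$, $L_m$ and maps $\iota_m$, $\tau_m$ such that $J_m$, $L_m$, $\coker\iota_m$ and $\coker\tau_m$ are free over $A_m$. Being free, $J_m$ embeds in $J=\N\otimes_{A_m}J_m$. Hence $\iota_m$ and $\tau_m$ are injective.

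The quotient of $\bigoplus_kt^k\otimes L_m$ by the corresponding relations \eqref{amalgam} is a model of $M$. It is obtained from $L_m$ by successive pushouts, attaching one translate at a time on the right or on the left. Each attachment is an injection whose cokernel is a translate of $\coker\iota_m$ or $\coker\tau_m$. So this model is free over $A_m$.
\end{proof}

The second lemma is only needed for Theorem \ref{linear} and its consequences.

\begin{lemma}\label{multiplicity}
Let $M$ be a non-zero finitely generated $S$-module. There is an integer $\mu\geq1$ with the following property. Suppose that $B\supseteq\N$ is a division ring of finite left dimension $d$ over $\N$, that $S$ extends to a crossed product $B*\Gamma$ with the same units $\Gamma$, and that the module structure of $M$ extends to $B*\Gamma$. Then $d$ divides $\mu$.
\end{lemma}
\begin{proof}
Fix a central series $1=\Lambda_0<\dots<\Lambda_r=\Gamma$ with infinite cyclic factors. To each non-zero finitely generated $\N*\Lambda_i$-module $M$ we assign integers $0\leq\delta_i(M)<2^i$ and $\mu_i(M)\geq1$, with two properties. First, they are unchanged when $M$ is twisted by conjugation by an element of $\Gamma$. Secondly, for a short exact sequence with middle term $M$, the number $\delta_i(M)$ is the maximum of $\delta_i$ over the non-zero outer terms, and $\mu_i(M)$ is the sum of $\mu_i$ over the outer terms attaining this maximum.

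Put $\delta_0=0$ and $\mu_0=\dim_\N$. For $i>0$, let $t$ generate $\Lambda_i$ modulo $\Lambda_{i-1}$, and let $S'=\N*\Lambda_{i-1}$. Choose a finitely generated $S'[t]$-submodule $L^+$ that generates $M$, and put $X^+=L^+/tL^+$. Define $L^-$ and $X^-$ in the same way using $t^{-1}$, and let $X=X^+\oplus X^-$. This is a finitely generated $S'$-module. If $X\neq0$, put
\[
\delta_i(M)=2^{i-1}+\delta_{i-1}(X),\qquad\mu_i(M)=\mu_{i-1}(X).
\]
If $X=0$, then $M=L^+=L^-$. It follows that finitely many $t$-translates of a finite generating set span $M$ over $S'$, and we put $\delta_i(M)=\delta_{i-1}(M)$ and $\mu_i(M)=\mu_{i-1}(M)$.

Any two choices of $L^+$ are connected by a chain of pairs with $tL\subseteq L'\subseteq L$. For such a pair, $L/tL$ is built from $L'/tL$ and $L/L'$, while $L'/tL'$ is built from $L'/tL$ and the twist $tL/tL'$ of $L/L'$. The same holds for $L^-$, so the definition is independent of the choices.

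The first property holds because conjugation by $\Gamma$ multiplies $t$ by a unit of $S'$. For the second, intersect $L^\pm$ with the submodule and project it to the quotient. Since $S'[t]$ and $S'[t^{-1}]$ are Noetherian and $t$ acts injectively, this gives a short exact sequence of the corresponding modules $X$, and the property follows by induction.

Finally, let $\mu=\mu_r(M)$. In the situation of the lemma, carry out the same construction over $B$. Since $B$ is finite over $\N$, choices of $L^\pm$ that are admissible over $B$ are admissible over $\N$. By induction on $i$, the number $\mu_i$ computed over $\N$ is $d$ times the one computed over $B$.
\end{proof}

\subsection{Specialising homology}
Let $\gamma\in\G^{(c)}$ normalise $G$. Put
\[
E=\langle G,\gamma\rangle,\qquad K=E\cap\G^{(c)}=G_c\langle\gamma\rangle,\qquad M=H_*(G;\N(K)E).
\]
Note that $E/K=\Gamma_c$. For $m\geq c$, let $\overline E$ and $\overline K$ be the images of $E$ and $K$ in $\G_m$. They are finitely generated torsion-free nilpotent groups. Put
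\[
\overline M_m=\Q((\overline K))\otimes_{\Q\overline K}H_*(G;\Q\overline E).
\]
The operator $\Psi$ of \eqref{psi} acts on $M$ and on each $\overline M_m$.

\begin{proposition}\label{special}
The following hold for all large $m$.
\begin{itemize}
\item[(i)] If $M=0$, then $\overline M_m=0$.
\item[(ii)] If $\Psi-1$ is injective on $M$, then it is injective on $\overline M_m$.
\item[(iii)] If $\Psi-1$ is non-zero on $M$, then it is non-zero on $\overline M_m$.
\end{itemize}
\end{proposition}
\begin{proof}
Write $A_m=A_m(K)$ and $P=A_mE\otimes_{\Z G}C$, and let $M_m=H_*(P)$. The terms of $P$ are projective over $A_m$. By Lemma \ref{free}, for large $m$ the cokernels of the differentials of $P$ are free over $A_m$. So the modules of boundaries are projective direct summands. As a complex of $A_m$-modules, $P$ is therefore the direct sum of its homology and a contractible complex.

Thus $M_m$ is projective over $A_m$, and its formation commutes with every extension of scalars. Using $A_mE=A_m\otimes_{\Q K}\Q E$ and the flatness in (F1), we obtain
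\[
M_m\subseteq\N(K)\otimes_{A_m}M_m=M,\qquad \overline M_m=\Q((\overline K))\otimes_{A_m}M_m,
\]
and $M_{m'}=A_{m'}\otimes_{A_m}M_m$ for $m'\geq m$. This proves (i).

The same argument shows that, for large $m$, the mapping cone of $\Psi-1\colon P\to P$ has projective homology over $A_m$. Under the hypothesis of (ii), $\Psi-1$ is injective on $M_m$, and its cokernel is the homology of the cone. So $\Psi-1$ is split injective over $A_m$, and (ii) follows.

For (iii), fix a large $m_0$. There is $z\in M_{m_0}$ with $(\Psi-1)z\neq0$. By projectivity, some $A_{m_0}$-linear map $M_{m_0}\to A_{m_0}$ takes a non-zero value $a$ on $(\Psi-1)z$. By Lemma \ref{field}, $a$ is a unit of $A_m$ for large $m$, so its image in $\Q((\overline K))$ is non-zero. Hence $(\Psi-1)z$ survives in $\overline M_m$.
\end{proof}

\section{Normalisers in the Mal'cev completion}\label{normalisers}

Let $\widetilde G$ be the set of $\gamma\in\G$ that normalise $G$ and satisfy $\Psi=1$ on $H_*(G;\Q\Gamma_m/I^l)$ for all $m$ and $l$. Equivalently, the automorphism induced by $\gamma$ acts on each of these spaces as multiplication by $\gamma$. So $\widetilde G$ is a group containing $G$ as a normal subgroup. Put $\widetilde K=\widetilde G\cap\G^{(c)}$.

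The following theorem is the core of the paper.

\begin{theorem}\label{rigid}\leavevmode
\begin{itemize}
\item[(a)] The group $\widetilde G/G$ is periodic.
\item[(b)] If $\gamma\in\varprojlim\Gamma_m$ normalises $G$, and $\Psi=1$ on $H_*(G;\Q\Gamma_m)$ for all $m$, then $\gamma\in G$.
\item[(c)] The finite subgroups of $\widetilde K/G_c$ have bounded order.
\end{itemize}
\end{theorem}

Put $S_G=\N(G_c)G$ and $M_G=H_*(G;S_G)$. We have $M_G\neq0$. Otherwise Proposition \ref{special}(i), with $\gamma=1$, would show that $H_*(G;\Q\Gamma_m)$ is torsion over $\Q[G_c/G_m]$ for all large $m$, contrary to the choice of $c$.

\begin{lemma}\label{shift}
Let $\gamma\in\G^{(c)}\setminus G$ normalise $G$, and define $E$, $K$ and $M$ as for Proposition \ref{special}. Then $\Psi-1$ is non-zero on $M$. It is injective if $\gamma$ has infinite order modulo $G$.
\end{lemma}
\begin{proof}
Let $i$ range over the non-trivial cyclic group $E/G=K/G_c$. Consider the rings
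\[
B=\N(G_c)K=\bigoplus_i\gamma^i\N(G_c),\qquad BE=\bigoplus_i\gamma^iS_G.
\]
The second decomposition is one of right $\Z G$-modules, so
\[
H_*(G;BE)=\bigoplus_i\gamma^iM_G=B\otimes_{\N(G_c)}M_G.
\]
This is a non-zero free $B$-module. By \eqref{psi}, $\Psi$ maps the $i$-th summand isomorphically onto the $(i-1)$-st. So $\Psi-1$ is non-zero on $H_*(G;BE)$, and it is injective if $E/G$ is infinite.

The ring $B$ is a Noetherian subring of the division ring $\N(K)$. By (F1) we have $M=\N(K)\otimes_BH_*(G;BE)$, and injectivity is preserved. By freeness $H_*(G;BE)$ embeds in $M$, so being non-zero is preserved as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We begin with (b). Multiplying $\gamma$ by an element of $G$, we may assume that $\gamma\in\G^{(c)}$. Here $\overline E=\Gamma_m$ for every $m$, so $\Psi=1$ on every $\overline M_m$. If $\gamma\notin G$, this contradicts Lemma \ref{shift} and Proposition \ref{special}(iii).

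\smallskip
For (a), suppose that $\gamma\in\widetilde G$ has infinite order modulo $G$. Some positive power of $\gamma$ maps into $\Gamma_c\leq\G_c$. Passing to this power and multiplying by an element of $G$, we may assume that $\gamma\in\G^{(c)}$. By Lemma \ref{shift} and Proposition \ref{special}(ii), we can choose $m$ as in Proposition \ref{depth} such that $\Psi-1$ is injective on $\overline M_m$.

Let $H=H_*(G;\Q\overline E)$, and let $H'$ be its quotient by the $\Q\overline K$-torsion. Then $H'$ embeds in $\overline M_m$, so $\Psi-1$ is injective on $H'$.

The groups $\Gamma_m\leq\overline E$ have the same Mal'cev completion, so $\Q\overline E/I^k=\Q\Gamma_m/I^k$. As $\gamma\in\widetilde G$, the submodule $(\Psi-1)H$ dies in $H_*(G;\Q\overline E/I^k)$ for every $k$. Its elements are therefore represented by cycles in $I^k(\Q\overline E\otimes C)$. Applying (F2) to the submodule of cycles gives
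\[
(\Psi-1)H\subseteq\bigcap_lI^lH.
\]
Let $e\in H'$. By (F2) there is $u\in1+I$ with $(\Psi-1)(ue)=u(\Psi-1)e=0$, and so $ue=0$. We conclude that $H'=IH'$.

On the other hand, let $V$ be the quotient of $H_*(G;\Q\Gamma_m)$ by its submodule $t_c(H_*(G;\Q\Gamma_m))$. By the choice of $m$, we have $V\neq IV$. The module $H=\Q\overline E\otimes_{\Q\Gamma_m}H_*(G;\Q\Gamma_m)$ maps onto
\[
V'=\Q\overline E\otimes_{\Q\Gamma_m}V=\Q\overline K\otimes_{\Q[G_c/G_m]}V.
\]
The group $G_c/G_m$ is normal of finite index in $\overline K$, so inverting the non-zero elements of $\Q[G_c/G_m]$ turns $\Q\overline K$ into a division ring. Since $V$ is torsion-free over $\Q[G_c/G_m]$, it follows that $V'$ is torsion-free over $\Q\overline K$. Hence $H'$ maps onto $V'$. But $V'/IV'=V/IV\neq0$, a contradiction.

\smallskip
For (c), let $K/G_c$ be a subgroup of $\widetilde K/G_c$ of finite order $d$, and put $E=GK$. Then $K=E\cap\G^{(c)}$ is normal in $E$. The ring $B=\N(G_c)K$ is a domain of dimension $d$ over $\N(G_c)$, and hence a division ring. Moreover, $BE=B*\Gamma_c$ contains $S_G=\N(G_c)*\Gamma_c$.

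Since $BE=S_G\otimes_{\Q G}\Q E$, Shapiro's lemma gives an isomorphism of $S_G$-modules $M_G\cong H_*(E;BE)$. So the module structure of $M_G$ extends to $B*\Gamma_c$. By Lemma \ref{multiplicity}, $d$ divides a number that depends only on $M_G$.
\end{proof}

\section{Residual properties of outer automorphism groups}\label{residual}

\subsection{Integral representations}
For $k\geq1$ consider the finite-dimensional space
\[
W_k=\g_k\oplus\bigoplus_{m,l\leq k}H_*(G;\Q\Gamma_m/I^l).
\]
Let $\alpha_k\colon\Aut(G)\to\GL(W_k)$ be the natural action. It preserves a lattice. In $\g_k$ we take the $\Z$-span of $\log\Gamma_k$. In the other summands we take the image of $H_*(G;\Lambda)$, where $\Lambda$ is the image of $\Z\Gamma_m$ in $\Q\Gamma_m/I^l$; this is finitely generated because $G$ is of type $\FP$.

Let $\beta_k\colon\G\to\GL(W_k)$ be given by the adjoint action on $\g_k$ and by multiplication on the other summands. It factors through a unipotent algebraic representation of $\G_k$, so its image $U_k$ is the group of rational points of the Zariski closure of $\beta_k(G)$. For both actions, $W_k$ is a quotient of $W_{k+1}$. By definition,
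\begin{equation}\label{agree}
\alpha_k(\phi)=\beta_k(\gamma)\text{ for all }k\quad\Longleftrightarrow\quad\gamma\in\widetilde G\text{ and $\gamma$ induces $\phi$}.
\end{equation}
Let $Z$ be the centre of $G$, and let $\mathbf Z=\bigcap_k\ker\beta_k$.

\begin{lemma}\label{centre}\leavevmode
\begin{itemize}
\item[(i)] The group $Z$ embeds in $\Gamma_m$ for large $m$. The group $\mathbf Z$ is central in $\G$, we have $Z\leq\mathbf Z\leq\widetilde G$, and $\mathbf Z/Z$ is periodic.
\item[(ii)] Given $m$, the groups $\ker\beta_k$ and $\mathbf Z$ have the same image in $\G_m$ for all large $k$.
\item[(iii)] If $\alpha_k(\phi)\in U_k$ for all $k$, then $\phi$ is induced by an element of $\widetilde G$.
\end{itemize}
\end{lemma}
\begin{proof}
The group $Z$ has finite rank, because $G$ has finite cohomological dimension. The subgroups $Z\cap G_m$ are isolated in $Z$ and intersect trivially, so they are eventually trivial. The group $\mathbf Z$ acts trivially on every $\g_k$, so it is central. By \eqref{agree}, $Z\leq\mathbf Z\leq\widetilde G$. By Theorem \ref{rigid}(a), every element of $\mathbf Z$ has a positive power in $G$, and hence in $Z$. This proves (i).

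Let $\phi$ be as in (iii). The sets $X_k=\{\gamma\in\G_k\mid\beta_k(\gamma)=\alpha_k(\phi)\}$ form an inverse system. The image of $X_k$ in $\G_m$, for $k\geq m$, is a coset of $\exp\mathfrak h$ for a Lie subalgebra $\mathfrak h$ of $\g_m$. For fixed $m$ these images stabilise, by dimension. The stable images map onto one another, so they are the projections of $\varprojlim X_k$. With \eqref{agree} this gives (iii), and taking $\phi=1$ gives (ii).
\end{proof}

\subsection{Inner automorphisms are separable}

\begin{proposition}\label{closed}
Let $(g_i)$ be a net in $G$ whose inner automorphisms converge to $\phi$ in the profinite topology of $\Aut(G)$. Then $\phi$ is conjugation by some $g\in G$. Moreover, $g$ can be chosen so that, along a subnet, $g^{-1}g_i\to1$ in the profinite topology of $G/ZG_m$ for every $m$. In particular, $\Out(G)$ is RF.
\end{proposition}
\begin{proof}
Pass to a subnet that converges in the profinite completion of $G$. For each $k$ we have $\beta_k(g_i)\to\alpha_k(\phi)$ in the congruence topology. By (F5) there is $h_k\in G$ with $\alpha_k(\phi)=\beta_k(h_k)$, and $\beta_k(h_k^{-1}g_i)\to1$ in the profinite topology of $\beta_k(G)$.

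Fix $m$. Let $\overline Z$ be the image of $Z$ in $\Gamma_m$, and let $Z_m$ be the intersection of $\Gamma_m$ with the image of $\mathbf Z$ in $\G_m$. By Lemma \ref{centre}(i), $Z_m/\overline Z$ is finite. By Lemma \ref{centre}(ii), for large $k$ the map $G\to\Gamma_m/Z_m$ factors through $\beta_k(G)$. So $h_k^{-1}g_i\to1$ in the profinite topology of $\Gamma_m/Z_m$.

It follows that the limit of $(g_i)$ in the profinite completion of $\Gamma_m/\overline Z$ lies in the finite set $h_kZ_m/\overline Z$. In particular, it is an element $y_m$ of $\Gamma_m/\overline Z$ itself. Viewed as cosets in the groups $\Gamma_m$, the $y_m$ map onto one another. We may therefore choose $\gamma\in\varprojlim\Gamma_m$ lying over all of them. Then
\begin{equation}\label{limit}
g_i\to\gamma\quad\text{in the profinite topology of }G/ZG_m,\text{ for every }m.
\end{equation}

On a finite characteristic quotient of $\Gamma_m$, both $\phi$ and conjugation by $\gamma$ agree with conjugation by $g_i$ for large $i$. Hence $\gamma$ normalises $G$ and induces $\phi$.

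Now let $H=H_*(G;\Z\Gamma_m)$. This is a finitely generated $\Z\Gamma_m$-module. The group $Z$ acts trivially on it, since central elements induce the identity automorphism. As $H$ has finitely many submodules of each finite index, (F4) shows that its $\Aut(G)$-invariant submodules $H'$ of finite index intersect trivially.

On each quotient $H/H'$, the map $\phi_*$ agrees with multiplication by $g_i$ for large $i$. By \eqref{limit}, so does multiplication by $\gamma$. Thus $\Psi=\gamma^{-1}\phi_*$ is the identity on $H$, and hence on $H_*(G;\Q\Gamma_m)=\Q\otimes H$. Theorem \ref{rigid}(b) gives $\gamma\in G$, and we take $g=\gamma$.
\end{proof}

\subsection{Linear quotients of the outer automorphism group}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $\mathbf A_k$ and $\mathbf U_k$ be the Zariski closures of $\alpha_k(\Aut(G))$ and $\beta_k(G)=\alpha_k(\Inn(G))$. Then $\mathbf A_k/\mathbf U_k$ is a linear algebraic group over $\Q$. Choose a faithful representation of it over $\Q$. The image of an arithmetic group under a representation defined over $\Q$ preserves a lattice, so we obtain
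\[
\rho_k\colon\Out(G)\to\GL_{d_k}(\Z),\qquad\ker\rho_k=\{[\phi]\mid\alpha_k(\phi)\in U_k\}.
\]
These kernels form a descending chain. By \eqref{agree} and Lemma \ref{centre}(iii), their intersection $T$ is the image of $\widetilde G$ in $\Out(G)$.

We show that $T$ is finite. The subgroup $\beta_k(\widetilde G)$ of $U_k$ preserves a lattice, so it contains the Zariski dense subgroup $\beta_k(G)$ with finite index. For large $k$, Lemma \ref{centre}(ii) gives $\widetilde G\cap\ker\beta_k\leq\mathbf Z\widetilde K$. Hence the image of $\widetilde K/G_c$ has finite index in $T$, and it suffices to prove that $\widetilde K/G_c$ is finite.

By parts (a) and (c) of Theorem \ref{rigid}, $\widetilde K/G_c$ has finite exponent. Its image in $\Out(G)$ is RF by Proposition \ref{closed}. An RF group of finite exponent is locally finite, by Zelmanov's solution of the restricted Burnside problem \cite{zelmanov}. The kernel of $\widetilde K/G_c\to\Out(G)$ embeds in the periodic abelian group $G\mathbf Z/G$. So $\widetilde K/G_c$ is locally finite, and by Theorem \ref{rigid}(c) it is finite. This proves (i).

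Let $V=H_*(G;\Q)$. The lower central factors of $\g_k$ and the spaces $I^a/I^{a+1}$ are quotients of tensor powers of $H_1(G;\Q)$, and $H_*(G;I^a/I^{a+1})=(I^a/I^{a+1})\otimes V$. So $W_k$ has an $\Aut(G)$-invariant filtration whose factors are subquotients of tensor powers of $V$. Every algebraic representation of $\mathbf A_k$ is a subquotient of a sum of tensor products of copies of $W_k$ and its dual. This proves (ii).

Since $\Out(G)$ is RF and $T$ is finite, there is a subgroup $O\leq\Out(G)$ of finite index with $O\cap T=1$. By (ii), the subgroup of $O$ acting trivially on $V$ has unipotent, hence torsion-free nilpotent, image under each $\rho_k$. It is therefore RTFN, and so bi-orderable.
\end{proof}

\begin{corollary}\label{torsionfree}
The conclusions of Theorem \ref{main} hold for $E=G$.
\end{corollary}
\begin{proof}
Part (i) is contained in Proposition \ref{closed}. Let $O$ be as above. For a prime $p$, let $O_p\leq O$ be the subgroup of finite index acting trivially on $(H_*(G;\Z)/\text{torsion})\otimes\mathbb F_p$.

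For $\phi\in O_p$, Theorem \ref{linear}(ii) shows that the eigenvalues of $\rho_k(\phi)$ are congruent to $1$ modulo every prime above $p$. So the reduction of $\rho_k(O_p)$ modulo $p$ is a $p$-group, and $\rho_k(O_p)$ is residually $p$-finite. Hence $O_p$ is residually $p$-finite. The group $O'=O_2\cap O_3$ and its images $\rho_k(O')$ are then torsion-free. This proves (ii).

For (iii), a finite union of cosets of a separable subgroup is closed, so it suffices to consider a virtually polycyclic subgroup $P\leq O'$. The subgroups $P\cap\ker\rho_k$ form a descending chain with torsion-free quotients and trivial intersection. Their Hirsch lengths stabilise, so $\rho_{k_0}$ is injective on $P$ for some $k_0$.

Let $\phi$ lie in the closure of $P$. By (F5), for each $k\geq k_0$ there is $\psi_k\in P$ with $\rho_k(\phi)=\rho_k(\psi_k)$. Applying $\rho_{k_0}$ shows that $\psi_k$ does not depend on $k$. Since $\phi\in O'$ and $O'\cap T=1$, we get $\phi\in P$.
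\end{proof}

\section{Finite extensions, graph products and an example}\label{extensions}

\begin{proof}[Proof of Theorem \ref{main}]
The group $E$ is finitely generated, so it has a characteristic subgroup $G$ of finite index that is RTFN and of type $\FP$. Let $F=E/G$ and $q=|F|$. Let $Z$ be the centre of $G$, which is free abelian of finite rank by Lemma \ref{centre}(i).

An automorphism $\phi$ of $E$ that is trivial on $G$ and on $F$ is determined by the cocycle $d_\phi\colon F\to Z$ given by $d_\phi(x)=\phi(x)x^{-1}$. This cocycle is a coboundary exactly when $\phi$ is conjugation by an element of $Z$.

Let $J\unlhd\Aut(E)$ consist of the conjugations by elements of $G$. We claim that $J$ is closed in the profinite topology. Suppose that the conjugations by $g_i\in G$ converge to $\phi\in\Aut(E)$. Then $\phi$ is trivial on $F$. Apply Proposition \ref{closed} to the restrictions to $G$. After passing to a subnet and multiplying by an element of $J$, we may assume that $\phi$ is trivial on $G$ and that $g_i\to1$ in the profinite topology of every $G/ZG_m$.

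Choose $m$ with $Z\cap G_m=1$. The virtually nilpotent group $E/Z^qG_m$ has a finite quotient $\Phi$ in which $Z/Z^q$ embeds. For large $i$, the image of $g_i$ in $\Phi$ lies in the image of $Z$, and $\phi(x)$ and $g_ixg_i^{-1}$ have the same image in $\Phi$ for all $x\in E$.

Thus $d_\phi$ is a coboundary modulo $Z^q$. Its class therefore lies in $qH^1(F;Z)=0$, and $\phi\in J$. This proves the claim. Since $\Inn(E)$ is a finite union of cosets of $J$, part (i) follows.

Let $A\leq\Aut(E)$ be the subgroup of finite index acting trivially on $F$. The group $A/J$ is RF by the claim. The map $A/J\to\Out(E)$ has finite kernel and image of finite index. The kernel of $A/J\to\Out(G)$ is a quotient of the finite group $H^1(F;Z)$. So some subgroup of finite index in $\Out(E)$ embeds in $\Out(G)$. Parts (ii) and (iii) now follow from Corollary \ref{torsionfree}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{raag}]
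A subgroup of a finitely generated RAAG is RTFN \cite{duchamp} and has finite cohomological dimension. If it is of type $\FP_\infty$, then it is of type $\FP$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{graph}]
We have to check that $G$ is of type $\FP$ and RTFN. Write $G_v$ for the group at a vertex $v$. Then $G$ is an amalgam $G'*_L(L\times G_v)$, where $G'$ and $L$ are graph products over smaller graphs. So $G$ is of type $\FP$ by induction on the number of vertices.

Let $g=g_1\cdots g_k$ be a non-empty reduced word, with $g_j\in G_{v_j}$. Map each vertex group to a group of upper unitriangular rational matrices so that no $g_j$ dies. Let $J_v$ be the corresponding algebra of strictly upper triangular matrices, graded by distance from the diagonal. Let $\mathcal A$ be the graph product of the algebras $\Q\oplus J_v$. It is a graded algebra, and $G$ maps to $1+\mathcal A_{>0}$.

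By the normal form for graph products of augmented algebras, $\mathcal A$ is the direct sum of the spaces $J_{u_1}\otimes\dots\otimes J_{u_l}$, taken over reduced words $u_1\cdots u_l$ in the vertices up to shuffling. The component of $g$ of length $k$ is $(g_1-1)\otimes\dots\otimes(g_k-1)\neq0$. So for large $s$ the element $g$ survives in the torsion-free nilpotent group $1+\mathcal A_{>0}/\mathcal A_{>s}$.
\end{proof}

Our example rests on the familiar device of factoring $\Z$ out of $\Z[1/q]$.

\begin{proof}[Proof of Proposition \ref{example}]
Let $q=p+1$, let $B=\langle a,b\mid bab^{-1}=a^q\rangle=\Z[1/q]\rtimes\Z$, and let $N=B*\langle x\rangle$. Put $G=N\rtimes\langle t\rangle$, where $t$ centralises $B$ and $txt^{-1}=xa$. This group is of type $\mathrm F$.

Since $q\equiv1\pmod p$, the group $B$ is residually $p$-finite, and hence so is the free product $N$ \cite{gruenberg}. The element $t$ acts unipotently on $H_1(N;\mathbb F_p)$, so it acts with $p$-power order on every characteristic finite $p$-quotient of $N$. Therefore $G$ is residually $p$-finite.

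For $r\in\Z[1/q]$, let $\theta_r$ fix $B$ and $t$ and send $x$ to $xa^r$. This defines a homomorphism $\Z[1/q]\to\Aut(G)$. The centraliser of $B$ in $N$ is trivial, so its centraliser in $G$ is $\langle t\rangle$. Hence $\theta_r$ is inner if and only if $r\in\Z$. Thus $\Out(G)$ contains the non-trivial divisible group $\Z[1/q]/\Z$, and it is not RF.
\end{proof}

\section{Open questions}

Ferov \cite{ferov} calls a group \emph{inner automorphism separable} if each non-inner automorphism stays non-inner on some finite characteristic quotient. Our finite quotients of $\Out(G)$ are built from homology in all degrees, and we do not know whether finite quotients of $G$ alone suffice.

\begin{question}
Is every RTFN group of type $\FP$ inner automorphism separable?
\end{question}

A finitely generated RTFN group is residually $p$-finite for every prime $p$ \cite{gruenberg}, and by Proposition \ref{example} a single prime is not enough.

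\begin{question}
Let $G$ be of type $\FP$ and residually $p$-finite for every prime $p$. Is $\Out(G)$ RF?
\end{question}

\end{document}
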